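# Differentiability of the Ising surface tension in irrational directions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Below the critical temperature the Ising model on $\mathbb Z^d$ has a surface tension, a norm on $\mathbb R^d$ whose dual unit ball is the Wulff crystal. Flat pieces of the crystal correspond to cusps of this norm. For every $d\ge3$ and every positive subcritical temperature, we show that the possible cusps at a direction are restricted by the lattice vectors orthogonal to it. In particular, every facet has a rational normal, and for $d=3$ the surface tension is differentiable in every irrational direction.

## 1 Introduction

The nearest-neighbor Ising ferromagnet on $\mathbb Z^d$ has two pure phases at every inverse temperature $\beta\in(\beta_c,\infty)$, with magnetizations $\pm m^*$. The free energy per unit area of an interface between them with unit normal $n$ is the *surface tension* $\tau(n)$. Extended by homogeneity, $\tau$ is convex [MMR]. The convex body
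$$W=\{x\in\mathbb R^d \mid x\cdot n\le\tau(n)\text{ for all }n\}$$
is the *Wulff crystal*. It is the shape of a large droplet of one phase inside the other [Bo1], [CP].

The law of rational indices in crystallography asserts that the facets of a crystal are parallel to lattice planes. Landau [La] explained it by cusps of the surface tension at rational directions. We prove this law for the Ising model. For $n\ne0$ put
$$K(n)=\{k\in\mathbb Z^d\mid k\cdot n=0\},\qquad V(n)=K(n)^\perp .$$
Thus $V(n)$ is the smallest rational subspace containing $n$.

**1.1 Theorem.** *Let $d\ge3$, $\beta_c<\beta<\infty$ and $n\in\mathbb R^d\setminus\{0\}$.*

*(a) The restriction of $\tau$ to $V(n)$ is differentiable at $n$.*

*(b) If $K(n)$ has rank at most one, then $\tau$ is differentiable at $n$.*

For $d=3$, part (b) covers every $n$ that is not a multiple of an integer vector. The face of $W$ with normal $n$ is the subdifferential of $\tau$ at $n$, so the theorem has a geometric form.

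*The face of $W$ with normal $n$ is parallel to the span of $K(n)$, and it is a single point if $K(n)$ has rank at most one. In particular, every facet of $W$ has a rational normal.*

Rational directions must be excluded, since at low temperature $W$ has facets orthogonal to the coordinate axes [BEF]. Part (b) is an effect of positive temperature. At zero temperature the surface tension is a multiple of the $\ell^1$-norm, which has a cusp at $(0,1,\sqrt2)$. We do not determine which rational directions carry facets.

For $d\ge3$ the coordinate facets were described at low temperature by Miracle-Solé [Mi], and Cerf and Kenyon [CK] computed the first-order expansion of $W$ in the temperature for $d=3$. To our knowledge, differentiability of $\tau$ was known only almost everywhere, by convexity. More is known for two-dimensional height functions. The dimer surface tension is explicit [KOS], and Sheffield [Sh] showed that localized phases of convex nearest-neighbor models have slopes in the dual lattice. Recent work on fluctuations includes the Gaussian scaling limit of tilted interfaces for $d=3$ at low temperature [LL] and the existence of non-translation-invariant Dobrushin states for $d\ge4$ and all $\beta>\beta_c$ [JL].

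The model for part (a) is the theorem of Auer and Bangert [AB] on the stable norm in codimension one. Related results for minimizers of periodic variational problems are in [Ma] and [CGN]. The proof in [AB] locates a possible jump of the derivative in the gaps of a minimizing lamination. A gap is disjoint from its translates and therefore has finite volume. Hence it can be cut along a hypersurface of small area, and the jump vanishes.

We carry this idea over to positive temperature, roughly as follows. A weak field $\kappa(n\cdot x+\theta)$ pins the interface. The resulting Gibbs measures are ordered in $\theta$ and permuted by translations, and they replace the lamination. The gap between the levels $\theta$ and $\theta+\eta$ is a random cluster on which two independent samples disagree. The free energy of a step of height $\eta$ is the cost of disconnecting this cluster. As in [AB], translations bound the volume of the gap, and we deduce that the cost is $o(\eta)$. A staircase of such steps tilts the interface at no first-order cost.

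The pinning has a free energy of its own, and we must show that it cannot hide a cusp. For this we prove that a cusp localizes the interface. This gives, at every temperature, one implication between two standard descriptions of the phase below the roughening transition, cf. [BFL], [BEF].

**5.4 Theorem.** *If $\tau$ is not differentiable at $n\neq0$, then there is a $K(n)$-invariant Gibbs measure $\mu$ in zero field with*
$$|\mu(\sigma_x)-m^*\operatorname{sgn}(n\cdot x)|\le C(1+|n\cdot x|)^{-4}\qquad(x\in\mathbb Z^d).$$

Section 2 collects the facts about the pure phases that we need. Section 3 introduces gaps and the estimate for cutting them. Section 4 bounds the jump of the derivative by the costs of steps and of pinning. Section 5 proves localization, and Section 6 proves Theorem 1.1.

## 2 The Ising Model and the Surface Tension

### 2.1 Free energies

Constants $c,C>0$ depend only on $d,\beta$ and, from Section 4 on, on two fixed vectors $n,v$. We write $B_r(x)=\mathbb Z^d\cap(x+[-r,r]^d)$, $B_r=B_r(0)$ and $\partial B_r=B_r\setminus B_{r-1}$. Diameters refer to the maximum norm, and $\operatorname{sgn}0=1$.

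For a finite set $\Lambda$ and a field $f\colon\Lambda\to\mathbb R$, the Ising measure gives $\sigma\in\{\pm1\}^\Lambda$ the weight
$$\exp\Big(\beta\sum_{xy}(\sigma_x\sigma_y-1)+\sum_x(f_x\sigma_x-|f_x|)\Big),$$
where $xy$ runs over the edges in $\Lambda$. Let $F(f)$ be minus the logarithm of the total weight, and let $m_x(f)$ be the mean of $\sigma_x$. A superscript $\xi$ indicates that the edges leaving $\Lambda$ are included, with boundary condition $\xi$.

We use the FKG and GHS inequalities and the Edwards–Sokal coupling [FV], [Gr]. GHS says that, for nonnegative fields, $\operatorname{Cov}(\sigma_x,\sigma_y)$ decreases when the field increases. In the Edwards–Sokal coupling an edge with equal spins is open with probability $1-e^{-2\beta}$. An open path has constant spin, and we call it a *plus path* or a *minus path*.

If $\xi\in\{\pm1\}^{\mathbb Z^d}$ and $\xi_xf_x\ge0$ for all $x$, put $I^\xi_\Lambda(f)=F^\xi(f)-F^+(|f|)$. By FKG,
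$$\frac{\partial I_\Lambda^\xi}{\partial|f_x|}=m^+_x(|f|)-\xi_xm_x^\xi(f)\ge0. \tag{2.1}$$
In particular, freezing a spin by letting $|f_x|\to\infty$ increases $I$. If $|n|=1$, $\xi_x=\operatorname{sgn}(n\cdot x)$ and $Q$ is a convex polytope with $0$ in its interior, then
$$\lim_{L\to\infty}L^{1-d}I^\xi_{LQ\cap\mathbb Z^d}(0)=\tau(n)\,\mathcal H^{d-1}(Q\cap n^\perp). \tag{2.2}$$
For cubes with a face orthogonal to $n$ this is the definition of $\tau$ [MMR]. The general case follows by freezing. Tiling $Q\cap n^\perp$ with small cubes gives the upper bound, and completing it with small cubes to the section of a large cube gives the lower bound.

### 2.2 The pure phases

Let $\phi$ be the infinite-volume FK-Ising measure, so that $m^*=\phi(0\leftrightarrow\infty)$. We use three known results, valid for all $d\ge3$ and $\beta>\beta_c$.

**(P1)** The restriction to $B_r$ of the FK-Ising measure in $B_{2r}$, with any boundary condition, is within $Ce^{-cr}$ of $\phi$ in total variation. This follows from [DGR, Corollary 1.4] and monotonicity in the boundary condition.

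**(P2)** With $\phi$-probability at least $1-Ce^{-cr}$, any two open paths of diameter at least $r$ in $B_{10r}$ are connected in $B_{10r}$, and no finite cluster of diameter at least $r$ meets $B_{10r}$. See [Pi, Theorem 3.1] and [Gr, Theorem 5.104], together with [Bo2].

**(P3)** In the plus phase, $\operatorname{Cov}(\sigma_x,\sigma_y)\le e^{-c|x-y|}$ [DGR, Theorem 1.1].

For $f\ge0$ we also have $\operatorname{Cov}(\sigma_x,\sigma_y)\le2(1-m_x)\le Ce^{-2f_x}$. Together with (P3) and GHS this gives, in any $\Lambda$ with plus boundary condition and field $f\ge0$,
$$0\le\operatorname{Cov}(\sigma_x,\sigma_y)\le Ce^{-c|x-y|-cf_x}. \tag{2.3}$$

**2.1 Lemma.** *Let $\mu,\mu'$ be Gibbs measures for two fields that agree with $f\ge0$ on $B_{9r}$, and put $p=\mu'(\sigma_0)-\mu(\sigma_0)$.*

*(a) If $f\le r^{-d}$ on $B_{9r}$, then $p\le C\mu(E)+Ce^{-cr}$, where $E$ is the event that $B_{9r}$ contains a minus path of diameter at least $r$.*

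*(b) If $f\ge\lambda$ on $B_{9r}$, where $0<\lambda\le1$, then $p\le Cr^de^{-c\lambda r}$.*

*Proof.* Under $\mu$, let $\mathcal C$ be the set of sites of $B_{8r}$ joined by a minus path to the complement of $B_{8r}$, and put $U=B_{8r}\setminus\mathcal C$. Condition on $\mathcal C$ and on the spins outside $B_{8r}$. The spins in $U$ then have free boundary condition and field $f+\zeta$, where $\zeta\ge0$ comes from the plus spins outside $B_{8r}$. Write $m_U$ for the magnetization at $0$ in $U$. By FKG and GHS, whenever $0\le f'\le f$,
$$p\le2\mu(U\not\supseteq B_{4r})+\mu\big[m^+_U(f')-m_U(f'+\zeta);\,U\supseteq B_{4r}\big]. \tag{2.4}$$
If $f'=0$ on $B_r$, then $m_U^+(f')\le m^*+Ce^{-cr}$ by (P1) and (P2).

(a) Take $f'=0$. The first term of (2.4) is at most $2\mu(E)$. In $U$ with field $\zeta$,
$$m_U(\zeta)=P(0\leftrightarrow\partial B_r)-2P(0\leftrightarrow\partial B_r,\ \sigma_0=-1).$$
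The first probability is at least $m^*-Ce^{-cr}$. Restoring $f$ changes the second by a bounded factor, so its mean is at most $C\mu(E)$.

(b) Take $f'=\lambda$ on $B_{2r}\setminus B_r$ and $f'=0$ elsewhere. The edge configuration dominates the one in zero field. Given the edges, the mean spin of a cluster is the hyperbolic tangent of its total field. Hence $m_U(f'+\zeta)\ge(m^*-Ce^{-cr})\tanh(\lambda r)$.

It remains to bound the first term of (2.4). Let $V_k$ be the mean of $|\mathcal C\cap B_k|$. Condition on the outside spins and on the part of $\mathcal C$ reached by paths avoiding $B_{k-1}$, and let $N$ be the number of its sites in $\partial B_k$. The remaining spins have field at least $\lambda$, apart from at most $N$ edges to minus spins. Deleting these edges changes probabilities by a factor at most $e^{CN}$. After the deletion, given the edges, the clusters have independent signs, and a cluster of size $s$ is negative with probability at most $e^{-2\lambda s}$.

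The set $\mathcal C\cap B_{k-1}$ lies in the negative clusters of the endpoints of the deleted edges. So its size is at least $s$ with conditional probability at most $e^{CN}2^Ne^{-2\lambda s}$, and it is empty if $N=0$. Therefore $V_{k-1}\le C\lambda^{-1}(V_k-V_{k-1})$. Iteration gives $V_{4r}\le Cr^de^{-c\lambda r}$. ∎

## 3 Gaps

### 3.1 The duplicated system

The following representation is that of Chayes, Machta and Redner [CMR]. Closely related constructions are cluster swapping [Sh] and the disagreement percolation of [AHP].

Let $f\le f'$ be fields on $\Lambda$. Let $\sigma,\sigma'$ be independent samples for these fields with free boundary condition, and let $\omega,\omega'$ be their Edwards–Sokal edges. We generate the edges from four independent coins per edge, one for each sample and each sign.

A *gap site* is a site with $\sigma_x=-1$ and $\sigma'_x=1$. A *gap edge* joins two gap sites and is open in $\omega$ or $\omega'$. Using a further coin, we *mark* each gap site $x$ with probability $1-e^{-2(f'_x-f_x)}$. Two sites are *linked* if they are joined by a path of gap edges. The *gap* is the set of sites linked to a mark, including the marks. Let $\gamma_x$ be the probability that $x$ belongs to it.

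We call an event *increasing* if it increases with $\sigma'$, with $-\sigma$ and with the coins that produce gap edges and marks, and decreases with the other coins. By FKG and independence, increasing events $E_i$ satisfy
$$-\log P\Big(\bigcap_i E_i^c\Big)\le\sum_i-\log(1-P(E_i)). \tag{3.1}$$
Given the spins, edges independently fail to be gap edges, each with probability at least $e^{-4\beta}$. So if $E_i$ requires a gap edge at a specified site, its term in (3.1) is at most $CP(E_i)$.

Divide $\Lambda$ into a left and a right part. Write $f|f'$ for the field equal to $f$ on the left and to $f'$ on the right.

**3.1 Lemma.** *We have $\gamma_x=\frac12(m_x(f')-m_x(f))$ and*
$$F(f|f')+F(f'|f)-F(f)-F(f')=-\log P(\text{no left mark is linked to a right mark}).$$
*If $f=f'$, then $P(x\text{ is linked to }y)\le\frac12\operatorname{Cov}(\sigma_x,\sigma_y)$ for $x\neq y$, also when both samples have plus boundary condition.*

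*Proof.* Put $\rho=(\sigma'-\sigma)/2$ and $\delta=f'-f$. Given $\sigma+\sigma'$, the variables $\rho$ form an Ising model on $\{\sigma\ne\sigma'\}$ with inverse temperature $2\beta$ and field $\delta$. Gap edges are its positive Edwards–Sokal edges, and marks are its ghost edges. Hence $\gamma_x=E\rho_x$, and for $\delta=0$ the link probability is at most $E\rho_x\rho_y$.

Exchanging $f$ and $f'$ on the right reverses the sign of $\delta$ there. This leaves the weight of a configuration of edges and marks unchanged, unless a cluster contains marks on both sides, in which case the weight becomes zero. ∎

Let $V_x$ be the event that $x$ is marked and linked to another mark. Since the coin at $x$ is independent of everything else,
$$P(V_x)\le2(f'_x-f_x)\gamma_x. \tag{3.2}$$

### 3.2 Cutting a thin gap

A gap of expected volume $G$ crosses an annulus of width $\ell$ with probability at most $G/\ell$. This is the analogue of the coarea bound in [AB]. At positive temperature it can be improved. The finite-energy step in the proof is of the kind used by Grimmett and Marstrand [GM].

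**3.2 Lemma.** *Let $\ell\ge2$, and let $Z_x$ be the event that a site of $B_\ell(x)$ is linked to a mark outside $B_{3\ell}(x)$. Then*
$$P(Z_x)\le\frac{C}{\ell\log\ell}\sum_{y\in B_{3\ell}(x)\cap\Lambda}\gamma_y .$$

*Proof.* Take $x=0$ and denote the sum by $G$. Let $a_r$ be the probability that a site of $B_r$ is linked to a mark outside $B_{3\ell}$. Let $N_r$ count the sites of $\partial B_r$ linked to such a mark by a path avoiding $B_{r-1}$, so that $a_r=P(N_r\ge1)$.

At most $N_r$ edges lead from these sites into $B_{r-1}$. Given the spins and all other coins, none of them is a gap edge with probability at least $e^{-4\beta N_r}$. In that case $B_r$ is reached and $B_{r-1}$ is not. Hence, for $k>0$,
$$a_r\le EN_r/k+e^{4\beta k}(a_r-a_{r-1}).$$
Summing over $\ell<r\le2\ell$ and using $a_{2\ell}\le G/\ell$, we get $\ell a_\ell\le G/k+e^{4\beta k}G/\ell$. Choose $k=(\log\ell)/(8\beta)$. ∎

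## 4 Pinned Interfaces

### 4.1 The pinning field

Fix $n\ne0$ and a primitive integer vector $v_0$ not parallel to $n$. Put $v=v_0/\|v_0\|_\infty$ and
$$J=\inf_{\varepsilon>0}\frac{\tau(n+\varepsilon v)+\tau(n-\varepsilon v)-2\tau(n)}{\varepsilon}.$$
By convexity, $\tau$ has a two-sided derivative at $n$ along $v$ exactly when $J=0$.

Choose a basis $b_1,\dots,b_d$ of $\mathbb Z^d$ with $b_2,\dots,b_d\perp v$ and $n\cdot b_d>0$. Rescale $n$ so that $n\cdot b_d=1$. The *prism* $\Pi$ consists of the sites $x$ for which $v\cdot x$ and the coordinates along $b_2,\dots,b_{d-1}$ lie in $[-L,L)$. Its *layer* $j$ is given by $\lfloor v\cdot x\rfloor=j$. Neighboring sites lie in equal or adjacent layers. There are $2L$ layers, and each consists of $A=\|v_0\|_\infty(2L)^{d-2}$ *columns* $x+\mathbb Zb_d$. Layer $j$ is *central* if $|j|\le L-\sqrt L$. The limit $L\to\infty$ is always taken first, and $o(\cdot)$ refers to it.

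Let $0<\kappa\le1$. A *$\kappa$-profile* is an odd Lipschitz function $h$ with $0\le h'\le2\kappa$ and $|h(t)|\ge\kappa|t|/2-1$. It is *stiff* if $h'\ge\kappa/2$. For $\vartheta\colon\mathbb Z\to\mathbb R$ consider on $\Pi$ the field
$$f_x=h\big(n\cdot x+\vartheta(\lfloor v\cdot x\rfloor)\big).$$
We write $F(\vartheta)$, $m_x(\vartheta)$ and $F^+(\vartheta)$ for $F(f)$, $m_x(f)$ and $F^+(|f|)$. Since $\sum_xe^{-2|f_x|}<\infty$, these are finite limits over truncations of $\Pi$. Only finitely many spins oppose the field, and the results of Section 3 remain valid.

Translation by $b_d$ shows that the free energies are invariant under $\vartheta\mapsto\vartheta+1$. Our functions $\vartheta$ contain an additive constant $\theta$, and $\langle\cdot\rangle$ denotes the average over $\theta\in[0,1]$. The function $m_x(\theta)$ increases from $-1$ to $1$, and $m_{x+b_d}(\theta)=m_x(\theta+1)$. Thus, for a sum over one column and $\eta>0$,
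$$\sum_x\big(m_x(\theta+\eta)-m_x(\theta)\big)\le2(\eta+1),\qquad\Big\langle\sum_x\big(m_x(\theta+\eta)-m_x(\theta)\big)\Big\rangle=2\eta. \tag{4.1}$$

Let $\mu_t$ be the maximal Gibbs measure on $\mathbb Z^d$ for the field $h(n\cdot x+t)$, and put $M(t)=\mu_t(\sigma_0)$. Define $M^+(t)$ in the same way for the field $|h(n\cdot x+t)|$, and put
$$p_h(t)=M^+(t)-\operatorname{sgn}(t)M(t)\in[0,2].$$

**4.1 Lemma.** *If $h$ is stiff, then $\mu_t$ is the only Gibbs measure for its field, for almost every $t$.*

*Proof.* Impose plus or minus boundary condition on $\Pi$, and normalize the boundary energy by subtracting its value at the configuration $\operatorname{sgn}(n\cdot x)$. Translation by $b_d$ shows that the free energies at $\theta=0$ and $\theta=1$ differ by $O(L^{d-2})$. Write this difference as the integral of the derivative in $\theta$, and divide by the number of columns. Dominated convergence gives
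$$\int_{\mathbb R}h'(t)\big(\tilde M(t)-\operatorname{sgn}t\big)\,dt=0,$$
where $\tilde M$ is the magnetization of either the maximal or the minimal Gibbs measure. These are ordered and $h'>0$, so they agree almost everywhere. Hence, for almost every $t$, the two measures have equal magnetizations at all sites, and they coincide. ∎

Let $h$ be stiff. By the symmetry $(x,\sigma)\mapsto(-x,-\sigma)$, the function $p_h$ is even almost everywhere. Call $t=n\cdot x+\theta$ the *height* of $x$. Near $x$, the measure in $\Pi$ lies between the measures in a large box with minus and plus boundary conditions. Moreover, $|m_x(\theta)-\operatorname{sgn}t|\le Ce^{-|h(t)|}$. Lemma 4.1 and dominated convergence therefore give the following rule.

**(L)** *In a bounded number of central layers, replace all magnetizations, and the probabilities of given local events at bounded heights, by their infinite-volume values. The sum of the absolute errors has average $o(A)$, uniformly in the layers.*

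The rule also applies to $m^+_x(|f|)$ and $M^+$. The *cost of pinning* is
$$g(h)=\limsup_{L\to\infty}\frac{\langle F(\theta)-F^+(\theta)\rangle}{2LA}-\tau(n).$$
For $h(t)=\kappa t$ we write $g(\kappa)$.

**4.2 Lemma.** *(a) For any profile, if $\vartheta(j)-\varepsilon j$ is bounded, then*
$$F(\vartheta)-F^+(\vartheta)\ge2LA\big(\tau(n+\varepsilon v)-o(1)\big).$$
*In particular, $g\ge0$.*

*(b) $g(\kappa)\to0$ as $\kappa\to0$.*

*(c) If $h_0,h_1$ are stiff and $h_a=(1-a)h_0+ah_1$, then*
$$g(h_1)-g(h_0)=\int_0^1\!\!\int_{\mathbb R}\big(|h_1(t)|-|h_0(t)|\big)\,p_{h_a}(t)\,dt\,da,$$
*and the corresponding difference at finite $L$ converges to this value.*

*Proof.* Imposing the boundary condition $\xi=\operatorname{sgn}(n\cdot x+\vartheta)$ increases $F(\vartheta)$. By Jensen's inequality the increase is at most $2\beta$ times the mean number of disagreeing boundary edges, which is $O(L^{d-2})$. So in (a) and (b) we may work with $I^\xi$.

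For (a), freeze the spins with $|n\cdot x|\ge(|\varepsilon|+1)L$, at a cost $o(1)$. Remove the remaining field, using (2.1). Then change $O(L^{d-2})$ boundary spins to obtain $\operatorname{sgn}((n+\varepsilon v)\cdot x)$. Now (2.2) applies, and the section has area $2LA|n+\varepsilon v|$ because $(n+\varepsilon v)\cdot b_d=1$.

For (b), freeze all spins outside separated cubes of side $R$ that tile the hyperplane of height zero, up to corridors of bounded width. This gives $g(\kappa)\le\delta_R+C\kappa R^2$, where $\delta_R\to0$ by (2.2).

For (c), differentiate in $a$ as in (2.1) and use (L). ∎

### 4.2 Staircases

Write $a|_jb$ for the function equal to $a$ on the layers up to $j$ and to $b$ on the others. Put
$$S_j(a,b)=F(a|_jb)+F(b|_ja)-F(a)-F(b),$$
and define the *cost of a step* by
$$s(\eta)=\limsup_{L\to\infty}\ \max_{j\text{ central}}\ A^{-1}\langle S_j(\theta,\theta+\eta)\rangle .$$
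A link between a left and a right mark contains a site of layer $j$. So Lemma 3.1, (3.1) and (4.1) give, for all $j$ and $\theta$,
$$0\le S_j(\theta,\theta+\eta)\le C(\eta+1)A. \tag{4.2}$$

Let $D$ be a positive integer and let $L$ run through its multiples. Consider the staircases $\vartheta^\pm(j)=\theta\pm\eta\lfloor j/D\rfloor$, and put
$$X(h)=\frac{D}{2LA}\big\langle F(\vartheta^+)+F(\vartheta^-)-2F(\theta)\big\rangle .$$
Define $X^+(h)$ in the same way with $F^+$.

**4.3 Proposition.** *Let $h$ be a $\kappa$-profile and $0<\Delta\le\eta\le1/\kappa$. Then $X(h)\ge0$ and $|X^+(h)|\le C\kappa\eta^2$. If $h$ is stiff, then*
$$X(h)\le\Big(1+\frac{C}{\kappa\Delta D}\Big)s(\eta)+C\Delta+o(1). \tag{4.3}$$

*Proof.* Let $\vartheta$ be one of the staircases. Let its levels in $\Pi$ be $\theta_0,\dots,\theta_N$, with steps after the layers $j_1<\dots<j_N$. Put
$$\pi_i=\theta_{i-1}|_{j_i}\theta_i,\qquad e_i=F(\pi_i)-F(\theta_{i-1}).$$
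By periodicity in $\theta$, the averages of $e_i$ for the two staircases add up to $\langle S_{j_i}(\theta,\theta+\eta)\rangle$.

Let $\vartheta_i$ be $\vartheta$ with the steps after the $i$-th omitted. Then $F(\vartheta_i)-F(\vartheta_{i-1})-e_i$ is a mixed second difference at the constant level $\theta_{i-1}$. One change acts on the layers up to $j_{i-1}$, the other on the layers beyond $j_i$, and they have opposite signs. Mixed derivatives of $F$ in the fields are minus covariances, so this difference is nonnegative by FKG. Summing over $i$ gives $X\ge0$.

For $F^+$, this mixed difference and the analogue of $S_{j_i}$ are both bounded in absolute value by
$$C(\kappa\eta)^2\sum_{x\text{ left},\ y\text{ right}}(1+|x-y|)\,e^{-c|x-y|-c|h(n\cdot y+\theta_i)|}\le C\kappa\eta^2A,$$
by (2.3). Here left and right refer to $j_i$. This bounds $X^+$.

To prove (4.3), choose layers $k_i\in(j_i,j_{i+1}]$ for $0<i<N$, and put $k_0=-L-1$ and $k_N=L-1$. For a function $\psi$ of the layers, let $\Phi_k^\psi$ be the free energy of the layers beyond $k$, as a function of the spins in layer $k$. Flipping one spin changes it by at most $C$. Let $E_i$ denote expectation for the field given by $\pi_i$, and put
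$$u_i=\Phi_{k_i}^\vartheta-\Phi_{k_i}^{\theta_i}.$$
Then $u_0=F(\vartheta)-F(\theta_0)$ and $u_N=0$.

We have $\vartheta=\pi_i$ on $(k_{i-1},k_i]$, and $\pi_i=\theta_i$ beyond $k_i$. Hence
$$\exp\big(\Phi^{\pi_i}_{k_{i-1}}-\Phi^\vartheta_{k_{i-1}}\big)=E_i\big[e^{-u_i}\,\big|\,\text{layer }k_{i-1}\big].$$
Since $\pi_i=\theta_{i-1}$ up to $k_{i-1}$, we also have $E_i\exp(\Phi^{\pi_i}_{k_{i-1}}-\Phi^{\theta_{i-1}}_{k_{i-1}})=e^{e_i}$. Jensen's inequality, applied to both identities, gives
$$E_iu_{i-1}\le E_iu_i+e_i .$$
The fields given by $\pi_i$ and $\pi_{i+1}$ are ordered, so a monotone coupling compares $E_iu_i$ with $E_{i+1}u_i$. We obtain
$$F(\vartheta)-F(\theta_0)\le\sum_{i=1}^Ne_i+C\sum_{i=1}^{N-1}\ \sum_{x\text{ in layer }k_i}|m_x(\pi_{i+1})-m_x(\pi_i)|. \tag{4.4}$$

It remains to choose the $k_i$. For $b=a+\eta$,
$$S_j(a,b)=\int_a^b\sum_{x\text{ right}}h'(n\cdot x+z)\big(m_x(b|_jz)-m_x(a|_jz)\big)\,dz .$$
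The last factor is nonnegative. For $z\ge b-\Delta$ it is at least $m_x(b-\Delta)-m_x(a|_jb)$. Since $h'\ge\kappa/2$, a sum over any set of sites on the right satisfies
$$\sum_x\big(m_x(b)-m_x(a|_jb)\big)\le\sum_x\big(m_x(b)-m_x(b-\Delta)\big)+\frac{2S_j(a,b)}{\kappa\Delta}.$$
The same argument applies on the left and to descending steps.

Use these bounds to compare both $\pi_i$ and $\pi_{i+1}$ with $\theta_i$ on the $D$ layers in $(j_i,j_{i+1}]$. Let $k_i$ minimize the inner sum in (4.4). By (4.1), the average of that sum is at most
$$4\Delta A+\frac{2}{\kappa\Delta D}\big\langle S_{j_i}(\theta,\theta+\eta)+S_{j_{i+1}}(\theta,\theta+\eta)\big\rangle.$$
Adding (4.4) for the two staircases proves (4.3). The steps at layers that are not central contribute $o(1)$, by (4.2). ∎

Lemma 4.2(a), with $\varepsilon=\pm\eta/D$, gives $X-X^+\ge J\eta-2Dg(h)-o(1)$. So for stiff $h$,
$$J\eta\le2Dg(h)+\Big(1+\frac{C}{\kappa\Delta D}\Big)s(\eta)+C\Delta+C\kappa\eta^2. \tag{4.5}$$

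## 5 Cusps and Rigid Interfaces

In this section $h$ is a stiff $\kappa$-profile and $\kappa$ is sufficiently small. The *width* $T(h)$ is the least $T\ge1$ such that $p_h(t)\le t^{-4}$ for almost all $|t|\ge T$.

### 5.1 Wide interfaces have cheap steps

**5.1 Lemma.** *$T(h)\le\kappa^{-2/3}$.*

*Proof.* For $t\ge\kappa^{-2/3}$ apply Lemma 2.1(b) with $r=\lfloor ct\rfloor$ and $\lambda=\min(1,\kappa t/4)$. It gives $p_h(t)\le Ct^de^{-c\sqrt t}\le t^{-4}$. ∎

**5.2 Proposition.** *Put $\alpha=1/(50d)$. There is a constant $T_0$ such that $T=T(h)\ge T_0$ implies $s(T/2)\le T^{1-2\alpha}$.*

*Proof.* Put
$$\eta=T/2,\qquad r=\lfloor T^{1/(10d)}\rfloor,\qquad w=\lfloor r^{d-1/2}\rfloor,\qquad Y=Tr^{-1/2}\log T .$$
By Lemma 5.1, $\kappa T\le T^{-1/2}$. Consider the duplicated system in $\Pi$ for the levels $\theta$ and $\theta+\eta$, with fields $f\le f'$, divided after a central layer $j$. Heights refer to $\theta$.

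Let $\Sigma$ be the union of the layers within $2w$ of $j$. Let $\Omega$ consist of the sites with $|t|\le2T$ in the layers within $w$ of $j$. Tile $\mathbb Z^d$ with cubes of side $r$, and call those meeting $\Omega$ *blocks*. There are at most $CTwr^{-d}A$ of them. In each block $B$ choose a site $x_B$, and put $B^*=B_{9r}(x_B)$. Call $B$ *interior* if $B_{20r}(x_B)\subseteq\Pi$. All but $o(A)$ blocks are interior.

*Step 1: an event of small cost.* Let $\mathcal A$ be the event that the following three conditions hold.

1. No event $V_x$ with $x\in\Sigma$ occurs.
2. No site $x\in\Sigma$ with $|t|>2T$ is linked to a mark outside $B_r(x)$.
3. For each interior block, $B^*$ contains a path of diameter at least $r$ that is a plus path of $\sigma$ if $x_B$ has nonnegative height, and a minus path of $\sigma'$ otherwise.

Each condition is an intersection of complements of increasing events. We estimate their contributions to (3.1), up to the errors in (L).

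By (3.2) and (4.1), condition 1 contributes at most $C\kappa T^2wA$.

For condition 2, let $t>2T$. Lower $f'$ to $f$ on $B_r(x)$, and call the new field $f''$. This changes the probability of the excluded event by a bounded factor, since $\kappa\eta r^d\le1$. By Lemma 3.1 the probability is at most $C(m_x(f'')-m_x(f))$. Now $f''\le|f|+2\kappa\eta\mathbf 1_{B_r(x)^c}$, so FKG and (2.3) give
$$m_x(f'')-m_x(f)\le m^+_x(|f|)-m_x(f)+C\kappa\eta\,e^{-cr-c\kappa t}.$$
By (L) we may replace $m_x^+(|f|)-m_x(f)$ by $p_h(t)\le t^{-4}$. For $t<-2T$, flip all spins and exchange the samples, noting that $t+\eta<-T$. Thus condition 2 contributes at most $Cw(1+Te^{-cr})A$.

For condition 3, let $q(t)$ be the $\mu_t$-probability that $B_{9r}$ contains a plus path of diameter at least $r$. It increases with $t$. By the definition of $T$, we have $p_h(t)>T^{-4}$ on a subset of $[T/2,T]$ of positive measure. Lemma 2.1(a) and symmetry give $q(-T/2)\ge cT^{-4}$. So each event required in condition 3 has infinite-volume probability at least $cT^{-4}$. Their contribution is at most $CTwr^{-d}A\log T$.

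Altogether, for $\theta$ outside a set of measure $o(1)$,
$$P(\mathcal A)\ge e^{-CYA}. \tag{5.1}$$

*Step 2: few blocks are bad.* Call an interior block $B$ *bad* if $B^*$ contains two paths of diameter at least $r$: a path of gap edges, and a plus path of $\sigma$ or a minus path of $\sigma'$. We claim that, for a suitable constant $C_1$,
$$P(\text{at least }C_1TA/r\text{ blocks are bad})\le e^{-TA}. \tag{5.2}$$

Let $\Omega'$ be the $30r$-neighborhood of $\Omega$ in $\Pi$. At most $CTA$ edges join it to the rest of $\Pi$. The sum of $|f|+|f'|$ over $\Omega'$ is at most $C\kappa T^2wA\le CTA$. So, at the price of a factor $e^{CTA}$, we may assume that both samples have zero field and free boundary condition in $\Omega'$.

Generate $\sigma$ from $\omega$ by attaching independent fair signs to the sites and giving each cluster the sign of its lexicographically first site. Let $\sigma^\pm$ be the configuration obtained if all clusters of diameter at least $r$ receive the sign $\pm$ instead. Treat $\sigma'$ in the same way. Let $\mathcal K_B$ be the event that one of the following occurs.

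- In $\omega$ or in $\omega'$, two open paths of diameter at least $r$ in $B_{10r}(x_B)$ are not connected there.
- For $(\sigma^+,\sigma'^+)$ or for $(\sigma^-,\sigma'^-)$, the set $B^*$ contains a path of gap edges of diameter at least $r$.

If the first alternative fails, then $(\sigma,\sigma')=(\sigma^a,\sigma'^b)$ on $B^*$ for some signs $a,b$. If $B$ is bad, then $(a,b)\ne(-,+)$. A gap edge for $(+,-)$ is also one for $(+,+)$. Hence $\mathcal K_B$ occurs whenever $B$ is bad.

The event $\mathcal K_B$ depends only on the edges and signs in $B_{10r}(x_B)$. Under $\phi\otimes\phi$ it has probability at most $Ce^{-cr}$. Indeed, (P2) bounds the first alternative. It also shows that $(\sigma^+,\sigma'^+)$ agrees on $B^*$ with two independent samples of the plus phase, up to an error $Ce^{-cr}$. For these, Lemma 3.1 and (P3) bound the probability of a long path of gap edges. The minus case is symmetric.

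By (P1) the same bound holds in $\Omega'$, conditionally on all edges and signs outside $B_{20r}(x_B)$. Among any $k$ blocks, at least $ck$ have disjoint boxes $B_{20r}(x_B)$. So $k$ given blocks are all bad with probability at most $e^{-crk}$. There are at most $e^{CTA}$ sets of blocks, and (5.2) follows.

*Step 3: the cut.* By (5.1) and (5.2), with probability at least $e^{-CYA}$ the event $\mathcal A$ occurs and fewer than $C_1TA/r$ blocks are bad. Suppose this happens, and count the blocks that are not interior as bad too.

By condition 1, a path of gap edges from a left to a right mark has both ends outside $\Sigma$. It therefore visits every layer within $w$ of $j$. By condition 2 it does so only in $\Omega$, and by condition 3 only in bad blocks. One of these layers has at most $CTr^{d-1}A/w\le CYA$ sites in bad blocks. Deleting the gap edges at these sites destroys all links between left and right marks.

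There are at most $e^{CYA}$ possibilities for the set of bad blocks and the layer. So there is a fixed set of at most $CYA$ edges whose deletion destroys all such links with probability at least $e^{-CYA}$. This event is independent of the coins on those edges. Requiring these coins to fail costs another factor $e^{-CYA}$.

By Lemma 3.1, $S_j(\theta,\theta+\eta)\le CYA$. For the exceptional values of $\theta$ we use (4.2). Hence $s(T/2)\le CY\le T^{1-2\alpha}$ for large $T$. ∎

### 5.2 Localization

**5.3 Proposition.** *If $J>0$, then $g(h)\le C\kappa$ and $T(h)\le C$ for all small $\kappa$ and all stiff $\kappa$-profiles $h$.*

*Proof.* Suppose $T=T(h)$ is large. Apply (4.5) with $\eta=T/2$, with $\Delta$ a small constant multiple of $\eta$, and with $D=\lceil T^{-1-\alpha}/\kappa\rceil$. By Lemma 5.1, $D\le2T^{-1-\alpha}/\kappa$ and $\kappa\eta^2\le T^{1/2}$. By Proposition 5.2, the term containing $s(\eta)$ is at most $CT^{1-\alpha}$. Hence $JT/4\le2Dg(h)$. Whether or not $T$ is large, we conclude that
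$$T(h)^{2+\alpha}\le C\big(1+g(h)/\kappa\big). \tag{5.3}$$

Now take $h(t)=\kappa t$, and put $G(\kappa)=g(\kappa)+\kappa$ and $\nu=2/(2+\alpha)<1$. By Lemma 4.2(c), $G$ is locally absolutely continuous, and almost everywhere
$$G'(\kappa)=1+\int|t|\,p_h(t)\,dt\le CT(h)^2\le C\big(G(\kappa)/\kappa\big)^\nu .$$
Thus $(G^{1-\nu})'\le C\kappa^{-\nu}$. Since $G(0+)=0$ by Lemma 4.2(b), integration gives $G(\kappa)\le C\kappa$.

A general stiff $\kappa$-profile satisfies $g(h)\le g(2\kappa)\le C\kappa$ by Lemma 4.2(c). Then (5.3) bounds its width. ∎

**5.4 Theorem.** *If $\tau$ is not differentiable at $n\neq0$, then there is a $K(n)$-invariant Gibbs measure $\mu$ in zero field with*
$$|\mu(\sigma_x)-m^*\operatorname{sgn}(n\cdot x)|\le C(1+|n\cdot x|)^{-4}\qquad(x\in\mathbb Z^d).$$

*Proof.* By convexity, $J>0$ for some coordinate vector $v$. Take $h(t)=\kappa t$ along a sequence $\kappa\to0$. By Proposition 5.3 we can choose $\theta$ such that $p_h(n\cdot x+\theta)\le C(1+|n\cdot x|)^{-4}$ for all $x$ and all these $\kappa$. The measures $\mu_\theta$ are $K(n)$-invariant, and $\mu_\theta(\sigma_x)=M(n\cdot x+\theta)$.

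For fixed $t$, the value $M^+(t)$ lies between $m^*$ and the corresponding magnetization in any box with plus boundary condition. So it tends to $m^*$. Any subsequential limit of the $\mu_\theta$ has the required properties. ∎

## 6 Proof of Theorem 1.1

A convex function with two-sided derivatives along a basis is differentiable. Derivatives along $n$ exist by homogeneity, and $V(n)$ has a basis of integer vectors. So it suffices to prove $J=0$ for $v$ as in Section 4, under the assumption
$$v\in V(n)\qquad\text{or}\qquad\operatorname{rank}K(n)\le1. \tag{6.1}$$
The assumption enters through the following lemma, which uses the volume bound for gaps from [AB].

**6.1 Lemma.** *Assume (6.1). For every large $\ell$ there is $\eta\in(0,1]$ such that the profiles $h(t)=\kappa t$ satisfy*
$$\limsup_{\kappa\to0}s(\eta)\le C\eta/\log\ell .$$

*Proof.* Put $w=\ell^{d+2}$, and let $\mathsf P$ be the orthogonal projection onto $V(n)$. Then $\mathsf P\mathbb Z^d$ is a lattice, the fibers of $\mathsf P$ in $\mathbb Z^d$ are the cosets of $K(n)$, and $z\mapsto n\cdot z$ is injective on $\mathsf P\mathbb Z^d$. Choose $\eta\le 1$ smaller than $|n\cdot z|$ for all nonzero $z\in\mathsf P\mathbb Z^d$ with $|z|\le2w$.

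Consider the duplicated system for $\theta$ and $\theta+\eta$, divided after a central layer $j$. The infinite-volume value of $\gamma_y$ is
$$\Gamma(y)=\tfrac12\big(M(n\cdot y+\theta+\eta)-M(n\cdot y+\theta)\big),$$
which depends only on $\mathsf Py$. As $z$ runs over the points of $\mathsf P\mathbb Z^d$ in any ball of radius $w$, the intervals $[n\cdot z,\,n\cdot z+\eta]$ are disjoint. Since $M$ is increasing with values in $[-1,1]$, the sum over these points satisfies
$$\sum_z\Gamma(z)\le1. \tag{6.2}$$

A *center* is a point $x\in\ell\mathbb Z^d$ with $|v\cdot x-j|\le w$ whose box $B_\ell(x)$ meets $\Pi$. Put $G(x)=\sum_{y\in B_{3\ell}(x)}\Gamma(y)$, and call $x$ *light* if $G(x)\le7\ell$. A *chain* is a sequence of centers with consecutive distances at most $\ell$ in the maximum norm, starting in $\{v\cdot x\le j-w/2\}$. It is *crossing* if it ends in $\{v\cdot x\ge j+w/2\}$.

We claim that every crossing chain $x_0,x_1,\dots$ contains at least $cw/\ell$ distinct light centers. If $K(n)$ has rank at most one, each coset meets $B_{3\ell}(x)$ in at most $6\ell+1$ sites. By (6.2) all centers are then light.

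If $v\in V(n)$, then $v\cdot x=v\cdot\mathsf Px$. So the numbers $|\mathsf P(x_i-x_0)|$ cross an interval $[0,cw]$, with $c\le1/2$, in steps of size at most $C\ell$. A center that is not light has a site with $\Gamma\ge(7\ell)^{-d}$ in its box $B_{3\ell}$. By (6.2), the values in $[0,cw]$ taken at such centers lie within $C\ell$ of at most $(7\ell)^d$ numbers. Since $\ell^{d+1}=w/\ell$, the claim follows.

Label each center by the least number of light centers in a chain ending there. Along a chain the label increases by at most one at a time, and only at light centers. So for each $1\le i\le cw/\ell$, the light centers with label $i$ form a set that meets every crossing chain. These sets are disjoint. One of them, say $\mathcal L$, therefore satisfies
$$\sum_{x\in\mathcal L}G(x)\le\frac{C\ell}{w}\sum_{\text{centers }x}G(x).$$
The sum of $\Gamma$ over a column has average $\eta$. Hence the right side has average at most $C\ell\eta A$.

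Exclude the events $V_x$ in the layers within $2w$ of $j$, and the events $Z_x$ of Lemma 3.2 for $x\in\mathcal L$. Then no left mark is linked to a right mark. Indeed, such a link would have both ends outside these layers, and it would produce a crossing chain with $Z_x$ occurring at every center.

For a light center, Lemma 3.2 gives
$$-\log(1-P(Z_x))\le\frac{CG(x)}{\ell\log\ell}+C_\ell\sum_{y\in B_{3\ell}(x)\cap\Pi}|\gamma_y-\Gamma(y)|.$$
To see this, note that $P(Z_x)\le1/2$ if the last sum is at most $\ell$. Otherwise use $P(Z_x^c)\ge e^{-C\ell^d}$. By (L), the last sums contribute $o(A)$ in total on average. Now Lemma 3.1, (3.1), (3.2) and (4.1) give
$$s(\eta)\le C\eta/\log\ell+C\kappa\eta^2w.\qquad∎$$

Suppose now that $J>0$. Inequality (4.5) is not yet sufficient, because $D$ must be large compared with $1/\kappa$, while $g$ may be of order $\kappa$. We use concavity to cancel the first-order cost of pinning.

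By Proposition 5.3, $g_0=\liminf_{\kappa\to0}g(\kappa)/\kappa$ is finite. From now on $\kappa$ runs through a sequence realizing this lower limit. Then
$$\liminf\frac{g(2\kappa)-2g(\kappa)}{\kappa}\ge0. \tag{6.3}$$

Let $H$ exceed the bound on the width in Proposition 5.3. Let $\chi$ be the odd function equal to $t$ on $[0,H]$, to $(3H-t)/2$ on $[H,3H]$, and to zero beyond $3H$. Put
$$h_a(t)=\kappa\big(t+a\chi(t)\big),\qquad-1\le a\le1 .$$
For $\kappa H\le1$ these are $\kappa$-profiles. The profiles $h_0$ and $h_1$ are stiff, and so are all convex combinations of $h_1$ and $2\kappa t$. Since $h_1(t)=2\kappa t$ for $|t|\le H$, Lemma 4.2(c) and Proposition 5.3 give
$$g(h_1)\ge g(2\kappa)-C\kappa H^{-2}. \tag{6.4}$$

Let $\mathsf f_a$ and $\mathsf f_a^+$ be the values of $\langle F(\theta)\rangle/(2LA)$ and $\langle F^+(\theta)\rangle/(2LA)$ for the profile $h_a$. Let $\tilde{\mathsf f}_a$ be the value of $\langle F(\vartheta^+)+F(\vartheta^-)\rangle/(4LA)$. Both $h_a$ and $|h_a|$ are affine in $a$, so $\tilde{\mathsf f}_a$ is concave in $a$. Hence
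$$X(h_0)=2D(\tilde{\mathsf f}_0-\mathsf f_0)\ge D(\tilde{\mathsf f}_1+\tilde{\mathsf f}_{-1}-2\mathsf f_0).$$
We have three estimates:
$$\begin{aligned}
\tilde{\mathsf f}_1&\ge\mathsf f_1,\\
\tilde{\mathsf f}_{-1}&\ge\mathsf f^+_{-1}+\tau(n)+\frac{J\eta-C\kappa\eta^2}{2D}-o(1),\\
\mathsf f_1^++\mathsf f_{-1}^+&\ge2\mathsf f_0^+-C\kappa^2H^3 .
\end{aligned}$$
The first is $X(h_1)\ge0$. The second follows from Lemma 4.2(a) and the bound on $X^+(h_{-1})$. The third follows from (2.3), since the second derivative of $F^+$ in $a$ is $-\kappa^2\operatorname{Var}\big(\sum_x|\chi(n\cdot x+\theta)|\sigma_x\big)$. Combining them with the definition of $g$ and Lemma 4.2(c), we obtain
$$X(h_0)\ge\frac{J\eta}2+D\big(g(h_1)-2g(\kappa)\big)-CD\kappa^2H^3-C\kappa\eta^2-o(1). \tag{6.5}$$

Take $\ell$ and $\eta$ as in Lemma 6.1. Fix $\Delta\in(0,\eta]$ and $R\ge1$, and put $D=\lceil R/\kappa\rceil$. Compare (6.5) with (4.3), and let first $L\to\infty$ and then $\kappa\to0$. By (6.3), (6.4) and Lemma 6.1,
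$$\frac{J\eta}2\le\Big(1+\frac{C}{\Delta R}\Big)\frac{C\eta}{\log\ell}+C\Delta+\frac{CR}{H^2}.$$
Letting $H\to\infty$, then $R\to\infty$, and then $\Delta\to0$ gives $J\le C/\log\ell$. Since $\ell$ is arbitrarily large, this contradicts $J>0$. ∎

## References

[AB] F. Auer, V. Bangert, Differentiability of the stable norm in codimension one, *Amer. J. Math.* 128 (2006).

[AHP] M. Aizenman, M. Harel, R. Peled, Exponential decay of correlations in the 2D random field Ising model, *J. Stat. Phys.* 180 (2020).

[Bo1] T. Bodineau, The Wulff construction in three and more dimensions, *Comm. Math. Phys.* 207 (1999).

[Bo2] T. Bodineau, Slab percolation for the Ising model, *Probab. Theory Related Fields* 132 (2005).

[BEF] J. Bricmont, A. El Mellouki, J. Fröhlich, Random surfaces in statistical mechanics: roughening, rounding, wetting, …, *J. Stat. Phys.* 42 (1986).

[BFL] J. Bricmont, J.-R. Fontaine, J. L. Lebowitz, Surface tension, percolation, and roughening, *J. Stat. Phys.* 29 (1982).

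[CK] R. Cerf, R. Kenyon, The low-temperature expansion of the Wulff crystal in the 3D Ising model, *Comm. Math. Phys.* 222 (2001).

[CP] R. Cerf, Á. Pisztora, On the Wulff crystal in the Ising model, *Ann. Probab.* 28 (2000).

[CGN] A. Chambolle, M. Goldman, M. Novaga, Plane-like minimizers and differentiability of the stable norm, *J. Geom. Anal.* 24 (2014).

[CMR] L. Chayes, J. Machta, O. Redner, Graphical representations for Ising systems in external fields, *J. Stat. Phys.* 93 (1998).

[DGR] H. Duminil-Copin, S. Goswami, A. Raoufi, Exponential decay of truncated correlations for the Ising model in any dimension for all but the critical temperature, *Comm. Math. Phys.* 374 (2020).

[FV] S. Friedli, Y. Velenik, *Statistical Mechanics of Lattice Systems*, Cambridge University Press, 2017.

[Gr] G. Grimmett, *The Random-Cluster Model*, Springer, 2006.

[GM] G. Grimmett, J. Marstrand, The supercritical phase of percolation is well behaved, *Proc. Roy. Soc. London Ser. A* 430 (1990).

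[JL] J. Jiang, S. Lang, No roughening transition for the Ising model on $\mathbb Z^d$ with $d\ge4$, arXiv:2611.27805.

[KOS] R. Kenyon, A. Okounkov, S. Sheffield, Dimers and amoebae, *Ann. of Math.* 163 (2006).

[La] L. D. Landau, The equilibrium form of crystals (1950), in *Collected Papers*, Pergamon, 1965.

[LL] B. Laslier, E. Lubetzky, GFF for 3D Ising interfaces in three moves of Tetris, arXiv:2611.16943.

[Ma] J. N. Mather, Differentiability of the minimal average action as a function of the rotation number, *Bol. Soc. Brasil. Mat.* 21 (1990).

[MMR] A. Messager, S. Miracle-Solé, J. Ruiz, Convexity properties of the surface tension and equilibrium crystals, *J. Stat. Phys.* 67 (1992).

[Mi] S. Miracle-Solé, Surface tension, step free energy, and facets in the equilibrium crystal, *J. Stat. Phys.* 79 (1995).

[Pi] Á. Pisztora, Surface order large deviations for Ising, Potts and percolation models, *Probab. Theory Related Fields* 104 (1996).

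[Sh] S. Sheffield, *Random Surfaces*, Astérisque 304 (2005).
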